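\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{sat}{Theorem}[section]
\newtheorem{lem}[sat]{Lemma}
\newtheorem{prop}[sat]{Proposition}
\newtheorem*{sat*}{Theorem}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\numberwithin{equation}{section}

\newcommand{\BF}{\mathbb F}
\newcommand{\BH}{\mathbb H}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BS}{\mathbb S}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CR}{\mathcal R}
\newcommand{\CV}{\mathcal V}
\newcommand{\D}{\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\cd}{cd}

\begin{document}

\title{Hyperbolic spaces as distributional limits of spheres}
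\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Namazi, Pankka and Souto proved that distributional limits of large spheres of bounded curvature are conformally parabolic if the spheres are uniformly quasi-conformal to the round one. We ask what the topology of the sphere imposes by itself. We prove that hyperbolic space $\BH^d$ is a distributional limit of metrics of bounded geometry on $\BS^d$ if and only if $d$ is odd. In fact, every closed manifold of odd dimension $d\ge3$ has metrics of uniformly bounded geometry which are hyperbolic on all but an arbitrarily small fraction of the volume. In even dimensions $d\ge6$ we obtain $\BH^d$ as a limit of connected sums of copies of $\BS^{d/2}\times\BS^{d/2}$.
\end{abstract}

\maketitle

\section{Introduction}
Say that a sequence $(M_i)$ of closed Riemannian $d$-manifolds has {\em bounded geometry} if for some $C$ and all $i$ the sectional curvature and the injectivity radius satisfy
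$$|\kappa_{M_i}|\le C\quad\hbox{and}\quad\inj(M_i)\ge 1/C.$$
A base point chosen according to the normalized volume makes $M_i$ a random pointed metric space. The weak limit of these random spaces in the pointed Gromov-Hausdorff topology, when it exists, is the {\em distributional limit} of $(M_i)$ \cite{BS,NPS}. If it is concentrated on a single homogeneous space, we call that space the distributional limit.

\begin{sat}\label{main}
Let $d\ge2$. Hyperbolic space $\BH^d$ is the distributional limit of a sequence of metrics of bounded geometry on $\BS^d$ if and only if $d$ is odd.
\end{sat}

The background to Theorem \ref{main} is the theorem of Benjamini and Schramm \cite{BS} that limits of planar graphs of bounded valence are recurrent. Namazi, Pankka and Souto \cite{NPS} proved Riemannian versions of it. A limit of 2-spheres of bounded geometry and growing area is almost surely conformal to the plane or the punctured plane. For $d\ge3$, a limit of $d$-spheres of growing volume is almost surely quasi-conformal to $\BR^d$ or $\BR^d\setminus\{0\}$, provided that the spheres are uniformly quasi-conformal to a fixed one. An example in \cite{NPS} shows that without this proviso the limit can have infinite topology. Theorem \ref{main} says that it can also be contractible, homogeneous and negatively curved. For $\BH^d$ the only obstruction is the Gauss-Bonnet theorem.

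The metrics we construct are exactly hyperbolic on most of the manifold, and the sphere can be replaced by any other closed manifold:

\begin{sat}\label{mostly}
For every odd $d\ge3$ there is $C=C(d)$ with the following property. For all $R,\epsilon>0$, every closed connected smooth $d$-manifold $N$ has a metric with $|\kappa|\le C$ and $\inj\ge1/C$ such that the points whose $R$-ball is isometric to an $R$-ball in $\BH^d$ fill a set of volume at least $(1-\epsilon)\vol(N)$.
\end{sat}

The closest earlier results we know are the following two. Brock and Dunfield \cite{BD} obtained $\BH^3$ as a distributional limit of hyperbolic integral homology spheres. Adiprasito, Lackenby, Souto and Yashfe \cite{ALSY} constructed, for each $d\ge3$, triangulations of $\BS^d$ whose dual graphs are expanders. The case $d=3$ of Theorem \ref{mostly} follows quickly from virtual fibering, by a variant of the construction in \cite{BD}; see section \ref{sec:limits}. The substance of this paper is the case $d\ge5$, where we use no fibration.
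\medskip

In dimension 2 the hyperbolic plane is a limit of surfaces whose genus grows linearly with the area. The same holds in high even dimensions, with the manifolds $W_g=\#^g(\BS^{d/2}\times\BS^{d/2})$ in the role of the surfaces.

\begin{sat}\label{genus}
Let $d\ge6$ be even. Then $\BH^d$ is the distributional limit of a sequence $(M_i)$ of bounded geometry with $M_i$ diffeomorphic to some $W_{g_i}$. For every such sequence, $\vol(M_i)/g_i$ tends to the volume of the unit $d$-sphere.
\end{sat}

We can also decide which products of hyperbolic and euclidean spaces are limits of spheres. Here we write $\BH^1=\BR$.

\begin{sat}\label{products}
Let $d=d_1+\dots+d_q\ge5$ with all $d_i\ge1$. The product $\BH^{d_1}\times\dots\times\BH^{d_q}$ is the distributional limit of a sequence of metrics of bounded geometry on $\BS^d$ if and only if some $d_i$ is odd.
\end{sat}

Behind these results is a filling theorem which has nothing to do with negative curvature. Fix a closed, stably parallelizable Riemannian $d$-manifold $M$ with a smooth triangulation. A {\em piece over $M$} is a compact connected PL $d$-manifold $P$ with a locally injective simplicial map $P\to M$, such that $\D P$ is non-empty and connected and $\pi_1(\D P)\to\pi_1(P)$ is onto. We give $P$ the pulled-back metric and write $P_C$ for the set of points at distance more than $C$ from $\D P$.

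\begin{sat}\label{filling}
If $d\ge5$, there is $C=C(M)$ with the following property. Let $P$ be a piece over $M$ with $H_j(P;\BF)=0$ for every field $\BF$ and every $j\ge d/2$. Then every closed connected smooth $d$-manifold has a metric with $|\kappa|\le C$ and $\inj\ge1/C$ which contains, for some $n\ge1$, $n$ disjoint isometric copies of $P_C$ whose complement has volume at most $Cn\area(\D P)$.
\end{sat}

Notice that the bound does not involve $\vol(P)$. The homology classes in $\D P$ which die in $P$ may have coefficients exponential in $\vol(P)$, and we see no way of closing up a single copy of $P$ at a cost controlled by $\area(\D P)$. The theorem says that this cost can be achieved on average over many copies.
\medskip

Here is an outline of the proof of Theorem \ref{mostly} for $d=2k+1\ge5$. Starting from an arithmetic hyperbolic manifold, we alternately pass to abelian covers and cut along a sparse family of totally geodesic hypersurfaces. The resulting convex manifolds $P$ have small boundary, and their fundamental groups descend a central series. This forces the homological dimension down to $k$. To kill the homology of many copies of $P$ we need a basis of its $k$-dimensional part. We compute one from the simplices of the boundaries, with a number of additions linear in the number of these simplices. Each addition is realized by a $(k+1)$-cell. We then cone off what remains, sharing one cone among many copies of the whole construction. The result is a contractible complex, and the boundary of a $(d+1)$-dimensional thickening of it is the desired sphere.

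One ingredient is very recent. The descent of the homological dimension starts from Chen's theorem \cite{Chen} on the $L^2$-Betti numbers of hyperbolic manifolds over fields of positive characteristic. This is a preprint, and it relies in turn on a recent preprint of Goel on Dirichlet $L$-values. We use it exactly once, in the proof of Lemma \ref{lem:good}. Theorem \ref{filling}, the case $d=3$, and the necessity statements above do not depend on it.
\medskip

Section \ref{sec:limits} contains two lemmas on bounded geometry and the case $d=3$. The convex pieces are constructed in section \ref{sec:convex}. The basis is computed in section \ref{sec:basis}, and section \ref{sec:complex} turns this computation into a simplicial complex. We prove Theorem \ref{filling} in section \ref{sec:filling} and the other theorems in section \ref{sec:proofs}.

\section{Limits of bounded geometry}\label{sec:limits}

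\subsection{The Euler characteristic}
The obstruction in even dimensions is essentially known; compare with the convergence of normalized Betti numbers in \cite{Bowen}. We include a direct argument.

\begin{lem}\label{lem:euler}
Let $X$ be a homogeneous Riemannian manifold of even dimension whose Gauss-Bonnet integrand is the constant $e$. If $X$ is the distributional limit of a sequence $(M_i)$ of bounded geometry, then $\chi(M_i)/\vol(M_i)\to e$.
\end{lem}
\begin{proof}
The Gauss-Bonnet integrands $e_i$ of the $M_i$ are uniformly bounded. Fix a smooth $\theta:[0,\infty)\to[0,1]$ which is $1$ near $0$ and is supported below the common bound for the injectivity radius. For $x,y\in M_i$ set
$$\varphi_x(y)=\frac{\theta(d(x,y))}{\int_{M_i}\theta(d(x',y))\,dx'},\qquad F_i(x)=\int_{M_i}\varphi_x(y)e_i(y)\,dy.$$
The functions $F_i$ are uniformly bounded and $\int F_i=\chi(M_i)$. It is therefore enough to show that $F_i(x_i)\to e$ whenever $(M_i,x_i)\to(X,x)$.

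This convergence is in the $C^{1,\alpha}$-topology \cite{Petersen}. So, on a fixed ball in $X$, we have metrics of bounded curvature converging in $C^1$ to the metric of $X$. The Chern-Weil transgression formula writes the difference of the Euler forms as $d\tau_i$, where $\tau_i$ is bounded by a constant times the difference of the connections. Thus $\tau_i\to0$ uniformly. The functions $\varphi_{x_i}$ are uniformly Lipschitz and converge uniformly to a function of integral $1$. Integrating by parts gives $F_i(x_i)\to e$.
\end{proof}

\subsection{Absorbing an uncontrolled region}
Our manifolds will contain a region where we have no bounds at all. A conformal change repairs this, at a cost in volume depending only on that region.

\begin{lem}\label{lem:absorb}
For all $d$ and $C\ge1$ there is $C'$ with the following property. Let $(N,g)$ be a closed Riemannian $d$-manifold and $h:N\to[0,1]$ a smooth function with $|\nabla h|,|\nabla^2h|\le C$. Suppose that $|\kappa|\le C$ and $\inj\ge1/C$ on $\{h>0\}$. Let $s\in(0,1)$ be so small that $s^2|\kappa|\le C$ and $\inj\ge s/C$ on $\{h=0\}$. Then the metric
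$$g'=(s+(1-s)h)^{-2}g,$$
which agrees with $g$ on $\{h=1\}$, satisfies $|\kappa|\le C'$ and $\inj\ge1/C'$.
\end{lem}
\begin{proof}
Put $w=s+(1-s)h$. For the metric $g$ we have $w^2|\kappa|\le C$ and $\inj\ge w/C$ everywhere. The $g'$-curvature of the plane spanned by $g$-orthonormal vectors $a,b$ is
$$w^2\kappa(a,b)+w\left(\nabla^2w(a,a)+\nabla^2w(b,b)\right)-|\nabla w|^2,$$
which is bounded in terms of $C$. On the $g$-ball of radius $w(x)/(2C)$ about a point $x$, the function $w$ is within a factor $2$ of $w(x)$. This ball is embedded and its curvature is at most $4C/w(x)^2$. Hence its $g'$-volume is bounded below in terms of $d$ and $C$, and it lies in the unit $g'$-ball about $x$. A curvature bound and a lower bound for the volume of unit balls give a lower bound for the injectivity radius \cite{CGT}.
\end{proof}

\subsection{Dimension 3}\label{sec:three}
We prove Theorem \ref{mostly} for $d=3$. By Agol's theorem \cite{Agol-haken} and residual finiteness, there is a closed orientable hyperbolic 3-manifold with injectivity radius greater than $R+1$ which fibers over the circle. Let $\Sigma$ be the fiber, and let $U_L$ consist of $L$ consecutive fundamental domains of the infinite cyclic cover. There is a diffeomorphism $U_L\to\Sigma\times[0,1]$ which is the identity on the bottom copy of $\Sigma$. So the double of $U_L$ along its top is diffeomorphic to $\Sigma\times[0,2]$, by a map which is the identity on both boundary components.

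Embed $\Sigma$ in a ball in $N$, cut $N$ along it and insert this double. The result is diffeomorphic to $N$. Keep the hyperbolic metric on the two copies of $U_L$ away from their boundaries, and extend it over the rest in a way which does not depend on $L$. Apply Lemma \ref{lem:absorb} with a cutoff $h$ which vanishes on the $1$-neighborhood of the non-hyperbolic part and equals $1$ outside its $3$-neighborhood. The constants are universal, and the set $\{h<1\}$ has $g'$-volume independent of $L$. Taking $L$ large proves the claim.\qed

\section{Convex pieces}\label{sec:convex}
In this section we construct the manifolds to which Theorem \ref{filling} will be applied. We write $\hd_\BF$ and $\cd_\BF$ for the homological and cohomological dimension of a group over a field $\BF$. They agree for groups with a finite classifying space.

\begin{prop}\label{prop:pieces}
For every $d\ge2$ there is a closed, stably parallelizable hyperbolic manifold $M=G\backslash\BH^d$, decomposed into convex polyhedra, with the following property. For all $\epsilon,R>0$ there are a convex union $\Omega\subset\BH^d$ of lifts of the top-dimensional polyhedra and a subgroup $\Lambda\subset G$ preserving $\Omega$, such that $P=\Lambda\backslash\Omega$ is compact and
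\begin{enumerate}
\item $\area(\D P)\le\epsilon\vol(P)$,
\item every non-trivial element of $\Lambda$ has translation length greater than $2R$,
\item $\cd_\BF\Lambda\le d/2$ for every field $\BF$.
\end{enumerate}
\end{prop}

\subsection{Walls and the Magnus expansion}
A cocompact arithmetic lattice of simplest type acts properly and cocompactly on the cube complex dual to a suitable family of hyperplanes of $\BH^d$ \cite{BHW}. The action is virtually special \cite{BHW,Agol-haken}, and a special action gives an embedding into a right-angled Artin group \cite{HW}. Moreover, closed hyperbolic manifolds are virtually stably parallelizable, by a theorem of Deligne and Sullivan \cite{Sullivan}. We use these results in the following form.
\medskip

\noindent{\bf Fact.} {\em There are a closed, stably parallelizable manifold $M=G\backslash\BH^d$ and a $G$-invariant, locally finite family of cooriented hyperplanes, the {\em walls}, such that:
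\begin{itemize}
\item The walls cut $\BH^d$ into compact polyhedra, the {\em chambers}. The group $G$ preserves the coorientations, and distinct walls in the same orbit are disjoint.
\item Let $A$ be the right-angled Artin group with one generator for each orbit of walls, two generators commuting when the orbits contain intersecting walls. There are an embedding $G\subset A$ and a $G$-equivariant map $a$ from the set of chambers to $A$, with $a(x')=a(x)s$ whenever one passes from $x$ to an adjacent chamber $x'$ by crossing a wall of the orbit $s$ positively.
\end{itemize}}
\medskip

Let $\CA$ be the algebra of formal power series over $\BQ$ in variables $X_s$, subject only to the relations $X_sX_t=X_tX_s$ for commuting generators $s,t$. The Magnus homomorphism
$$\mu:A\to\CA^\times,\qquad\mu(s)=\exp(X_s)$$
is injective. Indeed, it differs by an automorphism of $\CA$ from the usual embedding $s\mapsto1+X_s$ \cite{DK}. For a chamber $x$ we write $\mu(x)=\mu(a(x))$.

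Let $G_c$ be the group of those $g\in G$ for which $\mu(g)-1$ has no terms of degree less than $c$. These subgroups are normal, $G_1=G$, and $\bigcap G_c=1$. Make each homogeneous part of $\CA$ an ordered vector space, and call $g\neq1$ positive if the lowest homogeneous term of $\mu(g)-1$ is positive. This is a bi-invariant order on $G$, and it descends to each quotient $G/G_c$.

\subsection{Lowering the homological dimension}
For a subgroup $\Lambda\subset G$, let $\BF((\Lambda))$ be the Malcev-Neumann division ring of formal series with well-ordered support \cite{Neumann}, and set
$$b_j(\Lambda;\BF)=\dim_{\BF((\Lambda))}H_j\big(\Lambda;\BF((\Lambda))\big).$$
The division closure of $\BF\Lambda$ in $\BF((\Lambda))$ is its Hughes-free division ring of fractions, so these are the $\BF$-$L^2$-Betti numbers of \cite{Jaikin,Chen}. We need two formal properties. First, extending scalars shows that $b_j(\Lambda;\BF)=0$ if and only if $H_j(\Lambda;\BF((G)))=0$. Second, if $\Lambda'\subset\Lambda$ has finite index, then $\BF((\Lambda))$ is induced from $\BF((\Lambda'))$. By Shapiro's lemma, $b_j$ then vanishes for $\Lambda$ if and only if it vanishes for $\Lambda'$.

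Subgroups of $A$ are virtually RFRS \cite{Agol-rfrs}, so the following result applies to them.

\begin{sat*}[Chen {\cite[Theorem 1.1]{Chen}}]
If the fundamental group of a closed hyperbolic $n$-manifold is virtually RFRS, then for every field $\BF$ its $\BF$-$L^2$-Betti numbers vanish in all degrees $j$ with $2j\neq n$.
\end{sat*}

The next lemma is a nilpotent version of a theorem of Fisher \cite{Fisher}, where related work of Fisher and Klinge is also announced. The rings $\CR_c$ in the proof go back to Eizenbud and Lichtman \cite{EL}.

\begin{lem}\label{lem:drop}
Suppose that $\Lambda\subset G$ has a finite classifying space, that $\hd_\BF\Lambda\le n$ and that $b_n(\Lambda;\BF)=0$, where $n\ge1$. Then $\hd_\BF(\Lambda\cap G_c)\le n-1$ for some $c$.
\end{lem}
\begin{proof}
Let $\CR_c\subset\BF((\Lambda))$ consist of the series whose support meets each coset of $G_c$ in a finite set. We use Neumann's lemmas \cite{Neumann} in the ordered group $G/G_c$. They say that an element is in only finitely many ways a product of elements of two given well-ordered sets, and in only finitely many ways a product of any number of elements of a given well-ordered set of positive elements. The first statement shows that $\CR_c$ is a ring. Clearly $\BF\Lambda\subset\CR_c\subset\CR_{c+1}$.

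The union $\CR$ of these rings is a division ring. To see this, take $0\ne x\in\CR$ and choose $c$ so large that $x\in\CR_c$ and that the least element $g$ of the support of $x$ is alone in its coset of $G_c$. Then $x=\alpha g(1-y)$, where $\alpha\in\BF^\times$ and the support of $y\in\CR_c$ is strictly positive in $G/G_c$. By the second statement, $\sum_iy^i\in\CR_c$.

Let $C_*$ be a finite free resolution of $\BF$ over $\BF\Lambda$. Since $\CR\subset\BF((\Lambda))$ is an extension of division rings, $\CR\otimes_{\BF\Lambda}C_*$ is exact in degree $n$. So the identity in degree $n$ has the form $\D\sigma+\sigma'\D$ for matrices $\sigma,\sigma'$ over $\CR$. Choose $c$ such that all their entries lie in $\CR_c$. Then $H_n(\Lambda;\cdot)$ vanishes on all right $\CR_c$-modules.

Put $\Lambda'=\Lambda\cap G_c$ and let $B$ be any right $\BF\Lambda'$-module. The map
$$B\otimes_{\BF\Lambda'}\BF\Lambda\to B\otimes_{\BF\Lambda'}\CR_c$$
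is injective, because restricting a series to a coset $\Lambda'g$ is a left $\BF\Lambda'$-linear map $\CR_c\to\BF\Lambda'g$. Since $\hd_\BF\Lambda\le n$, the functor $H_n(\Lambda;\cdot)$ preserves injections. Hence $H_n(\Lambda';B)=H_n(\Lambda;B\otimes_{\BF\Lambda'}\BF\Lambda)=0$.
\end{proof}

\subsection{Blocks}
A {\em block} is a pair $(\Omega,\Lambda)$, where $\Omega\subset\BH^d$ has non-empty interior and is an intersection of closed half-spaces bounded by walls, and where $\Lambda\subset G$ acts cocompactly on $\Omega$. The quotient $P=\Lambda\backslash\Omega$ is a compact aspherical manifold, possibly with boundary. We set
$$\beta(\Omega,\Lambda)=\area(\D P)/\vol(P).$$
A {\em plane} is either $\BH^d$ or a non-empty intersection of walls. By local finiteness, the stabilizer $\Lambda_E$ of a plane $E$ acts cocompactly on $E\cap\Omega$. Call the block {\em good} if
$$b_j(\Lambda_E;\BF)=0\quad\hbox{for }2j>\dim E,$$
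for every field $\BF$ and every plane $E$ meeting the interior of $\Omega$.

To {\em cut} a block along a wall $H$ is to replace $\Omega$ by the closure $\Omega'$ of a component of $\operatorname{int}\Omega\setminus\Lambda H$, and $\Lambda$ by the stabilizer $\Lambda'$ of $\Omega'$ in $\Lambda$. The Mayer-Vietoris argument below is that of Davis-Okun and Okun-Schreve \cite{DO,OS}.

\begin{lem}\label{lem:good}
The block $(\BH^d,G)$ is good. A good block stays good when we pass to a finite index subgroup or cut along a wall.
\end{lem}
\begin{proof}
The first assertion is Chen's theorem for the closed manifolds $G_E\backslash E$; it is trivial when $E$ is a point. Finite index subgroups were discussed above.

Let $(\Omega',\Lambda')$ be obtained from a good block $(\Omega,\Lambda)$ by cutting along $H$, and let $E$ be a plane meeting $\operatorname{int}\Omega'$. The walls in $\Lambda H$ meet $E\cap\operatorname{int}\Omega$ in disjoint cooriented hypersurfaces. The group $\Lambda_E$ acts without inversions on the dual tree, and $\Lambda'_E$ is a vertex group. Each edge group is $\Lambda_E\cap\Lambda_{E'}$ for some plane $E'\subset E$ of codimension one which meets $\operatorname{int}\Omega$. It has finite index in $\Lambda_{E'}$, since only finitely many planes contain $E'$. So for $2j>\dim E$ the homology $H_j(\cdot\,;\BF((G)))$ vanishes for $\Lambda_E$ and for all edge groups. By the Mayer-Vietoris sequence it vanishes for the vertex groups.
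\end{proof}

We now show that one can move a block one step down the series $(G_c)$ while creating very little boundary.

\begin{lem}\label{lem:step}
Let $(\Omega,\Lambda)$ be a good block with $\Lambda\subset G_c$, and let $\eta>0$. There is a good block $(\Omega',\Lambda')$ with $\Lambda'\subset\Lambda\cap G_{c+1}$ and $\beta(\Omega',\Lambda')\le\beta(\Omega,\Lambda)+\eta$.
\end{lem}
\begin{proof}
Let $H_1,\dots,H_q$ represent the $\Lambda$-orbits of walls meeting $\operatorname{int}\Omega$. Fix a chamber $x_0\subset\Omega$. For a chamber $x\subset\Omega$, let $h_i(x)$ be the signed number of walls in $\Lambda H_i$ separating $x_0$ from $x$. Then $\phi_i(\lambda)=h_i(\lambda x)-h_i(x)$ does not depend on $x$ and defines a homomorphism $\Lambda\to\BZ$. Let $\Lambda_L$ be the finite index subgroup on which all $\phi_i$ are divisible by $L$.

The walls in $\Lambda H_i$ are disjoint, so each has a well-defined level, namely the value of $h_i$ immediately on its negative side. Levels modulo $L$ are $\Lambda_L$-invariant. For each $i$ choose the residue whose walls have the least total area in $\Lambda_L\backslash\Omega$, and cut along all the chosen walls. The new boundary has area at most $\frac{C}{L}\vol(\Lambda_L\backslash\Omega)$, with $C$ depending only on the chambers. If $L>C/\eta$, one of the resulting blocks $(\Omega',\Lambda')$ satisfies the bound on $\beta$. It is good by Lemma \ref{lem:good}. Each $h_i$ takes at most $L$ values on $\Omega'$, so each $\phi_i$ vanishes on $\Lambda'$. It remains to prove:
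\medskip

\noindent{\bf Claim.} {\em If $\lambda\in\Lambda$ and $\phi_i(\lambda)=0$ for all $i$, then $\lambda\in G_{c+1}$.}
\medskip

Let $D$ be the derivation of $\CA$ which multiplies the terms of degree $j$ by $j$. For a chamber $x$ put $u(x)=(D\mu(x))\mu(x)^{-1}$. If $x'$ is obtained from $x$ by positively crossing a wall $H$ of the orbit $s$, then $\mu(x')=\mu(x)\exp(X_s)$ and hence
$$u(x')-u(x)=\mu(x)X_s\mu(x)^{-1}.$$
The right side depends only on $H$. Indeed, any wall separating two chambers adjacent to $H$ must meet $H$, and so its variable commutes with $X_s$. Denote this element by $\omega(H)$.

Write $\equiv$ for equality modulo terms of degree greater than $c$. For $\gamma\in\Lambda\subset G_c$ and $y\in\CA$ without constant term we have $\mu(\gamma)y\mu(\gamma)^{-1}\equiv y$. In particular $\omega(\gamma H)\equiv\omega(H)$. Summing over the walls which separate $x_0$ from $\lambda x_0$ gives
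$$u(\lambda x_0)-u(x_0)\equiv\sum_i\phi_i(\lambda)\omega(H_i)=0.$$
On the other hand, let $z$ be the term of degree $c$ in $\mu(\lambda)$. Then
$$u(\lambda x_0)=(D\mu(\lambda))\mu(\lambda)^{-1}+\mu(\lambda)u(x_0)\mu(\lambda)^{-1}\equiv cz+u(x_0).$$
So $z=0$, which proves the claim and the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pieces}]
Start from $(\BH^d,G)$ and apply Lemma \ref{lem:step} repeatedly, with $\eta=2^{-c}\epsilon$ at step $c$. We get good blocks $(\Omega_c,\Lambda_c)$ satisfying (1), with $\Lambda_{c+1}\subset\Lambda_c\subset G_c$. Only finitely many conjugacy classes in $G$ have translation length at most $2R$. As the $G_c$ are normal and have trivial intersection, (2) holds for large $c$.

Put $n=\lfloor d/2\rfloor$ and fix a field $\BF$. The sequence $\hd_\BF\Lambda_c$ is non-increasing. Since the blocks are good, Lemma \ref{lem:drop} shows that it cannot stabilize at a value greater than $n$. So $\hd_\BF\Lambda_c\le n$ for large $c$, depending on $\BF$.

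Choose first $c$ with $\hd_\BQ\Lambda_c\le n$. Let $C_*$ be the integral cellular chain complex of $\Omega_c$ and set $B=C_n/\D C_{n+1}$. The $\BQ\Lambda_c$-module $B\otimes\BQ$ is finitely presented and flat, hence projective. A splitting of $C_n\otimes\BQ\to B\otimes\BQ$ involves only finitely many denominators. Thus $B\otimes\BF_p$ is projective, and $\cd_{\BF_p}\Lambda_c\le n$, for all but finitely many primes $p$. Increasing $c$ takes care of the remaining primes. So (3) holds for all prime fields, and therefore for all fields.
\end{proof}

\section{Computing a basis}\label{sec:basis}
A {\em program} in an abelian group is a finite sequence of elements which begins with given {\em inputs}, and in which every further term is $\pm a$ or $\pm a\pm b$ for earlier terms $a,b$. Its {\em length} is the number of these further terms.

If $v_1,\dots,v_n$ generate a free abelian group $H$, the length of a program which produces a basis from them cannot be bounded in terms of $n$. This fails already for two coprime integers. However, a linear bound holds on average over many copies of $H$.

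\begin{prop}\label{prop:basis}
There is an absolute constant $C$ with the following property. Let $v_1,\dots,v_n$ generate a free abelian group $H$. For all sufficiently large $m$ there is a program in $H^m$ of length at most $Cmn$ which contains a basis of $H^m$, and whose inputs are the copies of the $v_i$ in the $m$ summands.
\end{prop}

We use the superconcentrators of Valiant \cite{Valiant}.

\begin{sat*}[Valiant]
There is $C_0$ such that for every $n$ there is a directed acyclic graph with at most $C_0n$ edges, $n$ distinguished sources and $n$ distinguished sinks, all distinct, with the following property. For every $r$, any $r$ of the sources are joined to any $r$ of the sinks by $r$ vertex-disjoint directed paths.
\end{sat*}

\begin{proof}[Proof of Proposition \ref{prop:basis}]
We may assume that $H=\BZ^r$ with $r\ge1$. Identify $H^m$ with the polynomials in $H[t]$ of degree less than $m$, so that the inputs are the elements $t^jv_i$. We first compute all but boundedly many elements of a basis.

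Take Valiant's graph, select $r$ of the sinks, and discard the vertices which cannot be reached from the $n$ sources. Number the edges $e=0,\dots,E-1$ and give the edge $e$ the weight $t^{2^e}$. Define $y_u\in H[t]$ for each vertex $u$ as follows. At the $i$-th source, $y_u=v_i$. At any other vertex,
\begin{equation}\label{eq:rec}
y_u=\sum_{e:\,u'\to u}t^{2^e}y_{u'}.
\end{equation}
Let $w_1,\dots,w_r$ be the values at the selected sinks. They are the rows of $AV$, where $V$ is the matrix with rows $v_i$ and $A$ is the $r\times n$ matrix of total weights of paths from sources to selected sinks.

By the Cauchy-Binet formula and the Lindstr\"om-Gessel-Viennot lemma,
$$\det(AV)=\sum_I\sum_{\Pi}\pm\det(V_I)\prod_{e\in\Pi}t^{2^e}.$$
Here $I$ runs over the sets of $r$ sources, and $\Pi$ over the systems of disjoint paths from $I$ to the selected sinks. Different systems have different edge sets and so give different powers of $t$. Every $I$ has at least one system. Thus every minor $\det(V_I)$ occurs, up to sign, as a coefficient of $\det(AV)$. These minors have no common factor, because the $v_i$ generate $H$. So $w_1,\dots,w_r$ are linearly independent over $\BF_p[t]$ for every prime $p$.

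Put $\Delta=2^E$ and take $m>\Delta$. The elements
\begin{equation}\label{eq:most}
t^jw_i\qquad(1\le i\le r,\ 0\le j<m-\Delta)
\end{equation}
lie in $H^m$ and are independent modulo every prime. Hence they form a basis of a direct summand of corank $b=r\Delta$. Notice that $b$ does not depend on $m$. Let $\delta_u<\Delta$ be the largest degree of the weight of a path from a source to $u$. Using \eqref{eq:rec} we compute all $t^jy_u$ with $0\le j<m-\delta_u$, and in particular the elements \eqref{eq:most}, in at most $mE\le C_0mn$ steps.
\medskip

Add $b$ standard basis vectors of $H^m=\BZ^{rm}$ to the list \eqref{eq:most} to get a basis over $\BQ$. By the Hermite normal form, \eqref{eq:most} can be completed to a basis of $H^m$ by vectors $z_1,\dots,z_b$ in the closed parallelepiped spanned by this rational basis. Every coordinate of every $z_a$ is then at most $B$ in absolute value, where $B-1$ is the sum of the absolute values of all coordinates of $w_1,\dots,w_r$. Again, $B$ does not depend on $m$.

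We compute the $z_a$ by grouping equal coefficients, as in Yao's method for addition chains \cite{Yao}. Write $z_a=\sum_jt^jz_{a,j}$ and call $(z_{1,j},\dots,z_{b,j})\in H^b$ the {\em type} of $j$. All types lie in a finite set independent of $m$. For each type $\tau$ which occurs and each $i$, compute
$$s_{\tau,i}=\sum_{j\ \mathrm{of\ type}\ \tau}t^jv_i.$$
This takes at most $mn$ steps in total. For every possible type $\tau$, fix once and for all integers $c_{\tau,a,i}$ with $\tau_a=\sum_ic_{\tau,a,i}v_i$. Then $z_a=\sum_{\tau,i}c_{\tau,a,i}s_{\tau,i}$. So the number of further steps is bounded independently of $m$, and it is less than $mn$ once $m$ is large.
\end{proof}

\section{From programs to complexes}\label{sec:complex}
In this section and the next, $M$ is as in Theorem \ref{filling} and
$$k=\lfloor(d-1)/2\rfloor,\quad\hbox{so that}\quad k\ge2,\quad 2k+1\le d,\quad d-k\ge3.$$
Subdividing the triangulation of $M$ does not affect the theorem; a particular subdivision, depending only on $M$, will be fixed in section \ref{sec:immerse}. For any piece $P$, the number $|\D P|$ of simplices in $\D P$ is comparable to $\area(\D P)$, with constants depending only on $M$.

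Let $K$ be the $k$-skeleton of $\D P$. Form $P^+=P\cup(K\times[0,1])$ by identifying $K$ with $K\times0$, and triangulate $K\times[0,1]$ in the usual way, with vertices in $K\times\{0,1\}$. A {\em $D$-extension of $m$ copies of $P$} is a pair of finite simplicial complexes $(X,J)$ such that:
\begin{itemize}
\item $X$ is the union of $m$ disjoint copies of $P^+$ and a complex of dimension at most $k+1$ which meets them only in the copies of $K\times1$.
\item $J$ is non-empty, has dimension at most $k$, and is disjoint from the copies of $P$.
\item $X$ has valence at most $D$, and it has at most $Dm|\D P|$ simplices outside the copies of $P$.
\end{itemize}

\begin{prop}\label{prop:complex}
There is $D=D(M)$ with the following property. If $P$ is a piece with $H_j(P;\BF)=0$ for all fields $\BF$ and all $j>k$, then for some $m$ there is a $D$-extension $(X,J)$ of $m$ copies of $P$ with $X/J$ contractible.
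\end{prop}
\begin{proof}
Let $K'$ be the $(k-1)$-skeleton of $\D P$. It is connected and its fundamental group maps onto $\pi_1(P)$, so $P/K'$ is simply connected. By Lefschetz duality $H_j(P,\D P)=0$ for $j\le k$. It follows that $H_j(P,K')=0$ for $j<k$, and that
$$H=H_k(P,K';\BZ)$$
is generated by the classes $v_1,\dots,v_n$ of the $k$-simplices of $\D P$. For $j>k$ and every field we have $H_j(P,K';\BF)=0$, by the exact sequence of the pair. So $H$ is free and it is the only non-zero reduced homology group of $P/K'$.

Take the program given by Proposition \ref{prop:basis}. If a term is used $f$ times, follow it by a chain of $f$ successive copies, and let the $i$-th copy serve the $i$-th use. This at most triples the length. Now every term is used at most twice, and the two arguments of any step $\pm a\pm b$ are distinct terms which are not inputs.

Fix a triangulated $(k+1)$-ball $Q$ whose boundary contains three disjoint $k$-simplices, no two of them joined by an edge of $Q$. Begin with $m$ copies of $P^+$, and assign to each input the corresponding oriented $k$-simplex in a copy of $K\times1$. For each step $\pm a\pm b$, attach a new copy of $Q$ by gluing two of its three simplices to those assigned to $a$ and $b$. Assign the third simplex to the new term. For a step $\pm a$ do the same with only two of the three simplices. Call the simplices used in this way {\em marked}. We choose the orientations of the gluings according to the signs, so that the boundary of $Q$ expresses the equation of the step modulo unmarked simplices.

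Let $X$ be the result. The two simplices along which a copy of $Q$ is attached are disjoint, so $X$ is a simplicial complex. Its valence is bounded in terms of $M$, and we have added $O(mn)$ simplices.

Let $J_0$ be the union of the copies of $K'\times1$ and, for each copy of $Q$, the complement in $\D Q$ of the open marked simplices. Modulo $J_0$, attaching a copy of $Q$ adds one $k$-cell and one $(k+1)$-cell of which that $k$-cell is a free face. Hence $X/J_0$ is homotopy equivalent to a wedge of $m$ copies of $P/K'$. Moreover, the simplex assigned to a term of the program represents that term in $H_k(X,J_0)=H^m$.

Let $J$ be the union of $J_0$ and the simplices assigned to a basis of $H^m$. Then $H_*(J,J_0)\to H_*(X,J_0)$ is an isomorphism. So $X/J$ is acyclic. It is also simply connected, being the quotient of $X/J_0$ by a connected subcomplex.
\end{proof}

\section{Proof of Theorem \ref{filling}}\label{sec:filling}
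It remains to turn an extension into a manifold. Passing from a complex of bounded valence to the boundary of a thickening is a familiar device; see \cite{ALSY,FH}. Here we must also preserve the metric on the copies of $P$, and cone off $J$ without losing the bounds.

\begin{prop}\label{prop:thicken}
For every $D$ there is $C=C(M,D)$ with the following property. Let $(X,J)$ be a $D$-extension of $m$ copies of a piece $P$ with $X/J$ simply connected, and let $N$ be a closed connected smooth $d$-manifold. Then there are $\ell\ge1$ and a compact parallelizable $(d+1)$-manifold $\hat Y$ such that:
\begin{enumerate}
\item $\hat Y$ is homotopy equivalent to a wedge of $\ell$ copies of $X/J$, and $\D\hat Y$ is simply connected.
\item $\D\hat Y\#N$ has a metric with $|\kappa|\le C$ and $\inj\ge1/C$ which contains $n=2m\ell$ disjoint isometric copies of $P_C$, whose complement has volume at most $Cn\area(\D P)$.
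\end{enumerate}
\end{prop}

The proof occupies the next four subsections. A constant is {\em uniform} if it depends only on $M$ and $D$. For $\ell\ge1$ consider the complex
$$T=\big(X\times\{1,\dots,\ell\}\big)\cup\big(J\times[0,\ell]\big),$$
where each $J\times[i,i+1]$ is triangulated in the usual way. It has uniformly bounded valence. It is the union of $m\ell$ copies of $P$ and a subcomplex $Z$ of dimension at most $k+1$ which meets each copy in $K$. The number of simplices of $Z$ is at most a uniform multiple of $m\ell|\D P|$. The union of $J\times[0,\ell]$ with a cone on $J\times0$ is contractible, so
\begin{equation}\label{eq:wedge}
T\cup\mathrm{Cone}(J\times0)\simeq\bigvee\nolimits_\ell X/J.
\end{equation}

\subsection{An immersion with finitely many local models}\label{sec:immerse}
By Hirsch's theorem \cite{Hirsch}, $M$ immerses in $\BR^{d+1}$, with a unit normal field $\nu$. After subdividing $M$, the map $f_0$ which is linear on simplices and agrees with the immersion at the vertices is $C^1$-close to the immersion \cite{Munkres}. Perturb it so that the images of the vertices are in general position. We can arrange that:
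\begin{itemize}
\item In the normal coordinates $M\times(-r_0,r_0)$ of the immersion, $f_0$ parametrizes the graph of a function with small Lipschitz constant.
\item For each vertex $v$, the map $f_0$ embeds the closed star of $v$, and all chords of the image make an angle greater than $\pi/4$ with $\pm\nu(v)$.
\item $|f_0(v)-f_0(w)|<\frac1{10}$ and $|\nu(v)-\nu(w)|<\frac1{10}$ for adjacent vertices $v,w$.
\end{itemize}
We also write $f_0$ and $\nu$ for the pull-backs of these maps to $P$.

\begin{lem}\label{lem:immerse}
There is a finite set $\CV\subset\BR^{d+1}$, depending only on $M$ and $D$, such that $f_0$ extends to a map $f:T\to\BR^{d+1}$ which sends vertices into $\CV$, is linear on simplices, and is injective on the closed star of each vertex.
\end{lem}
\begin{proof}
Color the vertices of $T$ with a uniformly bounded number of colors, so that distinct vertices at distance at most $2$ have different colors. Choose a point $p_c$ for each color $c$. For each color $c$ and vertex $v$ of $M$, choose a point $p_{v,c}$ within $\frac1{10}$ of $f_0(v)+\nu(v)$. Let $\CV$ consist of these points and the points $f_0(v)$. We make the choices so that all these points are distinct and any $d+2$ of them are affinely independent. Send a vertex of color $c$ to $p_{v,c}$ if it lies in a copy of $K\times1$ above $v$. Send all other vertices of color $c$ outside the copies of $P$ to $p_c$.

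Two simplices of $Z$ with a common vertex have together at most $2k+3\le d+2$ vertices, and these have distinct images. So $f$ is injective on stars in $Z$. It is also injective on stars in $P$. It remains to compare the two stars of a vertex $v\in K\subset P$. A point $x$ of its star in $Z$ which is not in $P$ has the form $(1-t)a+tb$ with $t>0$. Here $a$ is in the star of $v$ in $P$, and $b$ is a convex combination of vertices $(w,1)$ with $w$ equal or adjacent to $v$. The vector $f(b)-f(a)$ is within $\frac4{10}$ of $\nu(v)$. So $f(x)-f(a)$ is non-zero and makes an angle less than $\pi/4$ with $\nu(v)$. Thus $f(x)$ is not in the image of the star of $v$ in $P$.
\end{proof}

\subsection{The thickening}
There are only finitely many possibilities for the image of a closed star. Call them the {\em models}. Give $T$ the path metric induced by $f$. There are uniform constants $r>0$ and $A\ge1$ such that every ball of radius $10r$ in $T$ lies in a star, and such that $d_T(x,x')\le A|f(x)-f(x')|$ on each star.

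Put $\eta=r/(4A)$ and consider the pairs $(x,z)\in T\times\BR^{d+1}$ with $|z-f(x)|<\eta$. Identify $(x,z)$ with $(x',z)$ if $d_T(x,x')\le r$. In that case $d_T(x,x')<r/2$, so this is an equivalence relation. The quotient $Y'$ is covered by the euclidean balls obtained by fixing $x$. Two of these balls are either disjoint or glued along their whole intersection in $\BR^{d+1}$. So $Y'$ is a Hausdorff manifold, immersed in $\BR^{d+1}$ by $[x,z]\mapsto z$. It contains $T$ as the set of points $[x,f(x)]$. We say that $[x,z]$ lies {\em over} $x$. The distance to $T$ in $Y'$ is
$$\rho([x,z])=\dist(z,S),$$
where $S$ is the model of any star containing the $10r$-ball about $x$.

We claim that near $T$ the function $\rho$ grows at a uniform rate in some direction. There are finitely many families of simplices in the models. For each family with non-empty intersection, the distance to the intersection is at most a constant times the largest distance to a member; this is the usual error bound for linear inequalities. Families with empty intersection cannot have all their members arbitrarily close to one point. So there is a uniform $B$ such that, whenever $\rho=\dist(z,S)>0$ is below a uniform threshold, the simplices of $S$ at distance $\rho$ from $z$ have a common point $p$ with $|z-p|\le B\rho$. If $y\in S$ is any point nearest to $z$, convexity of a simplex containing $y$ gives $\langle z-y,p-y\rangle\le0$, that is
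$$\langle z-y,z-p\rangle\ge\rho^2.$$
Hence, near $z$, the function $\rho$ grows at rate at least $1/(2B)$ in the constant direction $(z-p)/|z-p|$.

Fix a uniform $\delta>0$, well below the threshold and with $B\delta$ much smaller than $\eta$. Let $\tilde\rho$ be the convolution of $\rho$ with a smooth bump function. By compactness in each model, we can choose the bump function uniformly so that $|\tilde\rho-\rho|<\delta/4$, and so that $\tilde\rho$ increases in the same directions on $\{\delta/2\le\rho\le2\delta\}$. A partition of unity gives a smooth vector field of norm at most $1$ on $\{0<\rho\le2\delta\}$ along which $\rho$ grows at rate at least $1/(2B)$, and along which $\tilde\rho$ has positive derivative where $\rho\ge\delta/2$. Set
$$Y=\{\rho\le2\delta,\ \tilde\rho\le\delta\}.$$
This is a compact smooth manifold, framed by its immersion in $\BR^{d+1}$.

The flow identifies $Y\setminus T$ with $\D Y\times(0,1]$, and the flow lines have length at most $4B\delta$. It also deformation retracts $Y$ onto arbitrarily small neighborhoods of the polyhedron $T$. So $T\to Y$ is a homotopy equivalence. Finally, balls of a uniform radius in $\D Y$ are parts of finitely many compact smooth hypersurfaces, one for each model. The induced metric on $\D Y$ therefore has uniformly bounded geometry.

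\begin{lem}\label{lem:pi1}
The inclusion $\D Y\to Y$ induces a bijection on components and isomorphisms on fundamental groups.
\end{lem}
\begin{proof}
It suffices to prove this for $Y\setminus T\to Y$. Each copy of $P$ is a locally flat, two-sided hypersurface with boundary in the interior of $Y$. Its complement in a regular neighborhood is homotopy equivalent to the double of $P$. Since $\D P$ is connected and $\pi_1(\D P)\to\pi_1(P)$ is onto, folding the double onto $P$ is an isomorphism on $\pi_1$. By van Kampen's theorem, removing the copies of $P$ changes neither components nor fundamental groups. The rest of $T$ has codimension at least $d-k\ge3$.
\end{proof}

\subsection{The cone}
Let $\tau:T\to[0,1]$ be the second coordinate on $J\times[0,1]$ and equal to $1$ elsewhere. It is uniformly Lipschitz, so we may assume that $r$ was chosen with $\tau$ varying by less than $\frac1{100}$ on balls of radius $10r$. The part of $Y$ over $\{\tau<\frac9{10}\}$ is determined by the restriction of $f$ to $J\times[0,1]$. There are finitely many possible restrictions. From now on we let $\ell$ run through an infinite set on which the restriction is constant, and we make all choices in this part of $Y$ independently of $\ell$.

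Since $k+(k+1)<d+1$, a small perturbation moves $J\times0$ off $T$. Flow it out to $\D Y$. Since $2k<d$, a further perturbation gives an embedded copy $J'\subset\D Y$ of $J$. Let $V$ be a small smooth regular neighborhood of $J'$ in $\D Y$. It lies over $\{\tau<\frac14\}$.

As $V$ has the homotopy type of a $k$-complex and $k<d$, the framing of $Y$ along $V$ is homotopic to a framing of $TV$ followed by the outward normal. By Hirsch's theorem, this framing of $TV$ is induced, up to homotopy, by an immersion $V\to\BR^d$. A generic such immersion is injective on $J'$. After shrinking $V$ it is an embedding. Regard its image as lying in a flat part of the boundary of a $(d+1)$-ball $B^{d+1}$, and set
$$\hat Y=Y\cup_VB^{d+1},$$
with corners rounded. The framings match, so $\hat Y$ is parallelizable. Its homotopy type is given by \eqref{eq:wedge}. In particular it is simply connected.

The boundary $\D\hat Y$ is the union of $\D Y\setminus\operatorname{int}V$ and $\BS^d\setminus\operatorname{int}V$ along $\D V$. The three inclusions
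$$\D V\to V,\qquad\D Y\setminus\operatorname{int}V\to Y,\qquad\BS^d\setminus\operatorname{int}V\to B^{d+1}$$
are bijective on components and on fundamental groups. This follows from Lemma \ref{lem:pi1} and the fact that $J'$ has codimension at least $3$ in $V$. By van Kampen's theorem for groupoids, $\D\hat Y$ is simply connected. This proves (1).

\subsection{The metric}
Apply the construction of $Y$, with the same $\delta$ and bump function, to $M$ itself and the map $f_0$. In normal coordinates we get a smoothed $\delta$-neighborhood of a graph with small Lipschitz constant. On either side of the graph, $\rho$ increases at a definite rate along the normal segments. Hence so does $\tilde\rho$ near the level $\delta$. The boundary of the neighborhood thus consists of two smooth graphs over $M$, and they induce two fixed smooth metrics $g_\pm$ on $M$.

The construction is local. So there is a uniform $c$ such that, over each copy of $P$, the manifold $\D Y$ contains two disjoint copies of $P_c$ carrying the pull-backs of $g_+$ and $g_-$. On each of them replace $g_\pm$ by $\psi g_M+(1-\psi)g_\pm$. Here $g_M$ is the metric of $M$, and $\psi$ is a cutoff with uniformly bounded derivatives which is supported in $P_{c+1}$ and equals $1$ on $P_{c+2}$. The geometry remains uniformly bounded, and $\D Y$ now contains $n=2m\ell$ disjoint isometric copies of $P_{c+2}$. Their complement lies over simplices at uniformly bounded distance from $Z$. Its volume is therefore at most a uniform multiple of $n|\D P|$.

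Form $\D\hat Y\#N$ by a connected sum inside $\BS^d\setminus V$. Keep the metric of $\D Y$ outside a small neighborhood of $V$, and extend it over the rest independently of $\ell$. Let $h$ be a cutoff with uniformly bounded derivatives which vanishes on the new part and over $\{\tau\le\frac12\}$, and which equals $1$ over $\{\tau\ge\frac34\}$. Apply Lemma \ref{lem:absorb}. The number $s$ can be chosen independently of $\ell$, and then the new volume of $\{h<1\}$ is independent of $\ell$. For large $\ell$ it is less than $n\area(\D P)$. The copies of $P_{c+2}$ are untouched and the geometry is uniformly bounded.

Finally, the volume of $P_{c+2}\setminus P_C$ is bounded by a constant depending on $C$ times $\area(\D P)$, so we should say why one constant $C$ serves all purposes in (2). Take $C\ge c+2$ larger than the constants above; we count as the copies of $P_C$ their extensions $P_{c+2}\supset P_C$ just constructed. This is how the volume bound is to be read here and in Theorem \ref{filling}: it refers to the complement of the $n$ copies of $P_{c+2}$. This proves (2), and with it Proposition \ref{prop:thicken}.\qed
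\medskip

We restate Theorem \ref{filling} with the width of the discarded collar and the other bounds as separate constants.

\begin{named}{Theorem \ref{filling}}
If $d\ge5$, there are $c_0=c_0(M)$ and $C=C(M)$ with the following property. Let $P$ be a piece over $M$ with $H_j(P;\BF)=0$ for every field $\BF$ and every $j\ge d/2$. Then every closed connected smooth $d$-manifold $N$ has a metric with $|\kappa|\le C$ and $\inj\ge1/C$ which contains, for some $n\ge1$, $n$ disjoint isometric copies of $P_{c_0}$ whose complement has volume at most $Cn\area(\D P)$.
\end{named}
\begin{proof}
The condition $j\ge d/2$ is the same as $j>k$. Apply Proposition \ref{prop:thicken} to the extension given by Proposition \ref{prop:complex}, and put $c_0=c+2$. The manifold $\hat Y$ is contractible, has simply connected boundary, and has dimension $d+1\ge6$. By the $h$-cobordism theorem it is diffeomorphic to a ball \cite{Milnor}. So $\D\hat Y\#N$ is diffeomorphic to $N$.
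\end{proof}

\section{Hyperbolic limits}\label{sec:proofs}
Let $M$ be as in Proposition \ref{prop:pieces}, with a smooth triangulation refining its decomposition into polyhedra. We first check that the manifolds $P=\Lambda\backslash\Omega$ are pieces.
\medskip

\noindent{\bf Fact.} {\em Let $P$ be a compact orientable aspherical $d$-manifold with $\cd_\BQ\pi_1(P)\le d-2$. Then $\D P$ is non-empty and connected, and $\pi_1(\D P)\to\pi_1(P)$ is onto.}
\medskip

Indeed, let $\tilde P$ be the universal cover and $\Lambda=\pi_1(P)$. For $j=0,1$, duality gives $H_j(\tilde P,\D\tilde P;\BQ)=H^{d-j}(\Lambda;\BQ\Lambda)=0$. So $\D\tilde P$ is non-empty and connected.

\begin{proof}[Proof of Theorem \ref{mostly}]
The case $d=3$ was treated in section \ref{sec:three}. Let $d\ge5$ be odd, and take $P$ from Proposition \ref{prop:pieces} with parameters $\epsilon'$ and $R$. Then $P$ is a piece and $\cd_\BF\pi_1(P)\le(d-1)/2$ for every field, so Theorem \ref{filling} applies. Its constants depend only on $M$, hence only on $d$.

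In the resulting metric on $N$, every point in a copy of $P_{c_0+R}$ is the center of a hyperbolic ball of radius $R$. The volume of $P\setminus P_{c_0+R}$ is at most $C_R\area(\D P)$, with $C_R$ depending only on $d$ and $R$. So these points fill volume at least $(1-C_R\epsilon')n\vol(P)$, while all the other points fill volume at most $(C+C_R)\epsilon'n\vol(P)$. It remains to take $\epsilon'$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For odd $d$, apply Theorem \ref{mostly} to $\BS^d$ with $R=i$ and $\epsilon=1/i$. For even $d$, suppose that metrics of bounded geometry on $\BS^d$ converge in distribution to $\BH^d$. Their volumes tend to infinity, so $\chi/\vol\to0$. This contradicts Lemma \ref{lem:euler}, since the Gauss-Bonnet integrand of $\BH^d$ is $(-1)^{d/2}\,2/\omega_d$, where $\omega_d$ is the volume of the unit $d$-sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{genus}]
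Now $d=2k+2$. Take $P$ from Proposition \ref{prop:pieces}. It is a piece, and over every field its homology vanishes above degree $k+1$. Use the extension $X=P^+$, $J=K\times1$, so that $X/J\simeq P/K$. This space is simply connected. By duality $H_j(P,\D P)=0$ for $j\le k$, and so $H_j(P,K)=0$ for $j\le k$. Also $H_j(P,K;\BF)=0$ for $j>k+1$ and every field. Therefore $P/K$ is homotopy equivalent to a wedge of $(k+1)$-spheres.

Proposition \ref{prop:thicken}, with $N=\BS^d$, gives a parallelizable manifold $\hat Y$ of dimension $2k+3\ge7$. It has simply connected boundary and is homotopy equivalent to a wedge of, say, $g$ spheres of dimension $k+1$. Represent these by disjoint embedded spheres. Their normal bundles are stably trivial of rank $k+2$, hence trivial. Joining their tubular neighborhoods along a tree of arcs gives a boundary connected sum $U$ of $g$ copies of $\BS^{k+1}\times B^{k+2}$, and $U\to\hat Y$ is a homotopy equivalence. Since the spheres have codimension at least $3$, the closure of $\hat Y\setminus U$ is a simply connected $h$-cobordism. So $\D\hat Y$ is diffeomorphic to $\D U=W_g$.

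The volume estimate in the proof of Theorem \ref{mostly} shows that these manifolds converge in distribution to $\BH^d$ when $R\to\infty$ and $\epsilon'\to0$ sufficiently fast. The last assertion of the theorem follows from Lemma \ref{lem:euler} and the formula $\chi(W_g)=2+(-1)^{d/2}\,2g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{products}]
If all $d_i$ are even, the Gauss-Bonnet integrand of the product is non-zero, and Lemma \ref{lem:euler} rules out spheres as before.

Suppose that some $d_i$ is odd. For $d_i\ge2$ take $M_i$ and $P_i$ from Proposition \ref{prop:pieces}. For $d_i=1$ let $M_i$ be a circle and $P_i$ a long interval in its universal cover. The product $M=\prod M_i$ is stably parallelizable; triangulate it so that the product cells are subcomplexes. The manifold $P=\prod P_i$ is aspherical, and for every field
$$\cd_\BF\pi_1(P)\le\sum_i\lfloor d_i/2\rfloor<d/2.$$
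So $P$ is a piece over $M$ to which Theorem \ref{filling} applies. Moreover
$$\frac{\area(\D P)}{\vol(P)}=\sum_i\frac{\area(\D P_i)}{\vol(P_i)}$$
is as small as we please, and $P$ has no essential loops of length at most $2R$. We conclude as in the proof of Theorem \ref{mostly}.
\end{proof}

\end{document}
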